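\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\Qcat}{\operatorname{Qcat}}
\newcommand{\secat}{\operatorname{secat}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
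\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\eps}{\varepsilon}

\title[Complex cobordism and the category of powers]{Complex cobordism and the
Lusternik--Schnirelmann category of Cartesian powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Rational Lusternik--Schnirelmann category is computed by a linear invariant,
module category. We prove an asymptotic integral form of this theorem, with
complex cobordism in place of the rational numbers. For every finite
connected complex $X$, the category of $X^n$ exceeds its $\MU$-module
category by $o(n)$. The same holds for the sectional category of the powers
of any fibration. Stabilization costs only a bounded amount, and the passage
from the sphere spectrum to $\MU$ is governed by the nilpotence theorem.
Ordinary homology cannot replace $\MU$, and the error cannot be bounded.
We construct $4$-dimensional complexes with
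$\cat(X^n)=2n-\lfloor n/b\rfloor$ for each $b\geq2$, and a $5$-dimensional
complex for which $\cat(X^n)-n$ is sublinear and tends to infinity.
The generating function of the sequential topological complexities of the
last complex is not rational. This disproves the remaining part of the
rationality conjecture of Farber and Oprea.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
The Lusternik--Schnirelmann category, normalized so that $\cat(*)=0$,
satisfies $\cat(X\times Y)\leq\cat X+\cat Y$. The product problem asks what
is lost in this inequality. Ganea asked whether anything is lost when $Y$ is
a sphere \cite{Ganea}, and Iwase found that the inequality can be strict even
then \cite{Iwase}. Further examples, also with $Y=X$, are due to Iwase
\cite{IwaseA} and Stanley \cite{Stanley}. They are built from Hopf invariants
whose suspensions or smash products vanish. A general reference is
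\cite{CLOT}.

For simply connected rational spaces of finite type the problem is solved.
Hess proved that category equals the module category of Halperin and Lemaire
\cite{Hess,HL}, and Félix, Halperin, and Lemaire proved that it is additive
\cite{FHL}. Parent has recently shown that a finer rational invariant,
homology nilpotency, is not additive \cite{Parent}. In that example one
factor $S^2$ erases the difference between homology nilpotency and category,
and the two invariants then agree on all further products with $S^2$.

That example suggests asking which part of the integral category survives
repeated multiplication. For a finite connected complex $X$, subadditivity
gives a limit
\[
 \sigma(X)=\lim_{n\to\infty}\frac{\cat(X^n)}{n}=\inf_n\frac{\cat(X^n)}{n},
\]
which we call the \emph{growth rate} of category. We show that $\sigma(X)$ is
determined by linear data, and we identify the coefficients that are needed.

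Recall that $\cat X\leq k$ if and only if the Ganea fibration $G_k(X)\to X$
has a section. Given a ring spectrum $E$, replace each fibre $F$ by
$E\wedge F_+$ and ask for a section of augmentation one. The least $k$ for
which one exists is the \emph{$E$-module category} $\cat_E(X)$.
For $E=H\Q$ this is rational module category. For the sphere spectrum it is
the invariant $\Qcat X$ of Scheerer, Stanley, and Tanré \cite{SST}. One has
\[
 \cat_{H\Z}(X)\leq\cat_{\MU}(X)\leq\Qcat X\leq\cat X .
\]

\begin{theorem}\label{thm:main}
For every finite connected CW complex $X$,
\[
 \cat(X^n)=\cat_{\MU}(X^n)+o(n),\qquad
 \sigma(X)=\inf_{n\geq1}\frac{\cat_{\MU}(X^n)}{n}.
\]
In particular $\sigma(X)\leq\cat_{\MU}(X)$. The same statements hold for the
sectional category of the Cartesian powers of any fibration over $X$ with
nonempty fibres.
\end{theorem}

There is no hypothesis on the fundamental group. The theorem shows that the
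failure of the product formula is systematic. Whenever complex cobordism does
not detect the category of $X$, one has $\cat(X^n)<n\cat X$ for all large
$n$, and the deficit grows linearly. For example,
$\cat(\mathrm{Sp}(k)^n)=kn+o(n)$, although $\cat\mathrm{Sp}(k)>k$ for
$k\geq2$ (Corollary~\ref{cor:Sp}).

The first step of the proof gives an exact integral counterpart of the
behaviour of Parent's example under products with spheres.

\begin{theorem}\label{thm:stable}
Let $X$ be a finite connected CW complex of dimension $d$. For every
connected CW complex $Y$ and every $n\geq1$,
\[
 \cat(X\times Y)\leq\Qcat X+\max\{\cat Y,\,d+1\},\qquad
 \cat(X^n)\leq n\Qcat X+d+1 .
\]
If $s>d$ and $k_1,\dots,k_s\geq1$, then
$\cat(X\times S^{k_1}\times\dots\times S^{k_s})=\Qcat X+s$.
\end{theorem}

Rationally, $\cat(X^n)$ is an integer multiple of $n$. Our third theorem
shows that the integral growth rate need not be an integer. It also shows
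that neither the error term nor the coefficients in
Theorem~\ref{thm:main} can be simplified.

\begin{theorem}\label{thm:examples}
Let $\iota_1,\iota_2$ be the inclusions of the two $2$-spheres below, and let
$\eta\colon S^4\to S^3$ be the suspended Hopf map.
\begin{enumerate}
\item[(a)] For a prime $p$ and an integer $b\geq2$, the complex
\[
 X_b=\bigl(S^2\vee(S^2\cup_{p^b}e^3)\bigr)\cup_{p[\iota_1,\iota_2]}e^4
\]
satisfies $\cat(X_b^n)=2n-\lfloor n/b\rfloor$ for all $n$.
Thus $\sigma(X_b)=2-1/b$.
\item[(b)] For $X_\eta=(S^2\vee S^2)\cup_{[\iota_1,\iota_2]\circ\eta}e^5$,
the difference $\cat(X_\eta^n)-n$ is $o(n)$ and tends to infinity.
\item[(c)] There is a simply connected finite complex $X$ with
$\cat(X^n)=2n$ and $\cat_{H\Z}(X^n)\leq n$ for all $n$.
\end{enumerate}
\end{theorem}

These examples settle a problem on the sequential topological complexities
$\TC_r(X)$. Farber and Oprea \cite{FO} conjectured that, for every finite
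complex,
\begin{equation}\label{eq:FO}
 \mathcal F_X(x)=\sum_{r\geq1}\TC_{r+1}(X)\,x^r=\frac{P(x)}{(1-x)^2}
\end{equation}
for an integer polynomial $P$, and that $P(1)=\cat X$. Farber, Kishimoto, and
Stanley disproved the second assertion and proved a cohomological version of
the conjecture \cite{FKS}. Their example still satisfies \eqref{eq:FO}, and
rationality has continued to be verified in special cases; see for instance
\cite{GJ}.

\begin{corollary}\label{cor:FO}
The series $\mathcal F_{X_b}$ is not of the form \eqref{eq:FO}. The series
$\mathcal F_{X_\eta}$ is not rational: it has the unit circle as a natural
boundary.
\end{corollary}

\subsection{The mechanism of the proof}
Suppose that $f\colon G_c(X)\to X$ has a section with coefficients in $\MU$.
Then so does every power $f^{\times n}$, and the stable Euler class of
$f^{\times n}$ has positive Adams--Novikov filtration. Its $s$th power has
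filtration at least $s$ and lives in a spectrum whose connectivity is bounded
below linearly in $n$. The sublinear vanishing curve of Hopkins and Smith
kills this power for some $s=o(n)$.

We thus obtain, stably, $o(n)$ local sections of $f^{\times n}$. Composing
these with the covers defining $G_c(X)$ would multiply the number of open
sets by $o(n)$. We avoid this by letting the $n$ coordinates pass from one
local section to the next along different walls, in general position.
The cost is then additive, and $\Qcat(X^n)\leq cn+o(n)$.

It remains to make stable sections unstable. A cover of $Y$ by $t+1$ sets is
pulled back from a cover of the simplex $\Delta^t$. The lifting problem over
$X\times Y$ can therefore be solved over $X\times\Delta^t$, whatever the
dimension of $Y$. Its fibres are at least $(t-1)$-connected, so for $t>d$ it
lies in the stable range.

Section~\ref{sec:prelim} develops the tools on joins and Euler classes.
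Sections~\ref{sec:stable} and~\ref{sec:MU} prove
Theorems~\ref{thm:stable} and~\ref{thm:main}.
Section~\ref{sec:family} attaches a complex to a stable map and bounds the
category of its powers from below. Sections~\ref{sec:fraction}
and~\ref{sec:error} treat the examples, and Section~\ref{sec:consequences}
gives applications and further questions.

\section{Joins and Euler classes}\label{sec:prelim}
Throughout, $X$ is a finite connected CW complex of dimension $d\geq1$; the
case of a point is trivial. Fibrations have nonempty fibres. For a fibration
$q\colon Z\to X$, write $q^{\times n}\colon Z^n\to X^n$ for its Cartesian
power and $q^{*k}$ for its $k$-fold fibrewise join.

We use Milnor's description of joins. A lift of a map $B\to X$ to
$q^{*(k+1)}$ is a partition of unity $\mu_0,\dots,\mu_k$ on $B$, together
with a lift to $Z$ over each set $\{\mu_a>0\}$. The \emph{sectional category}
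$\secat q$ is the least $k$ for which $q^{*(k+1)}$ has a section
\cite{Schwarz}; it is at most $d$. For the based path fibration $p_X$ one has
$\secat p_X=\cat X$, and $p_X^{*(k+1)}$ is the Ganea fibration
$G_k(X)\to X$. Note that $p_X^{\times n}=p_{X^n}$.

\subsection{Two constructions with partitions of unity}
The first lemma is the standard argument behind the product inequality.

\begin{lemma}\label{lem:support}
Let $q_1,\dots,q_n$ be fibrations over a space $B$. Suppose given finitely
many continuous functions $\varphi_{i,a}\colon B\to[0,\infty)$ and a section
of $q_i$ over each set $\{\varphi_{i,a}>0\}$. Suppose that at each point of
$B$ some $\varphi_{i,a}$ is positive for every $i$, and at most $N+n$ of all
the functions are positive. Then the $(N+1)$-fold join of the fibre product
of the $q_i$ has a section.
\end{lemma}
\begin{proof}
Let $S$ be a set of pairs $(i,a)$ in which every $i$ occurs. Put
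\[
 \varphi_S=\max\Bigl\{0,\ \min_{(i,a)\in S}\varphi_{i,a}
             -\max_{(i,a)\notin S}\varphi_{i,a}\Bigr\},
\]
where an empty maximum is zero. Choosing one pair in $S$ for each $i$ gives a
section of the fibre product over $\{\varphi_S>0\}$. For fixed $|S|$ these
open sets are disjoint. Each point lies in the one for which $S$ indexes the
functions positive at that point. Now normalize the $N+1$ functions
$\sum_{|S|=k}\varphi_S$, for $n\leq k\leq N+n$.
\end{proof}

Applied to barycentric coordinates, the lemma gives a map
\begin{equation}\label{eq:product-map}
 q^{*(c+1)}\times q'^{*(c'+1)}\longrightarrow(q\times q')^{*(c+c'+1)}
\end{equation}
over the product of the bases. Hence $\secat$ is subadditive, and we may define
\[
 \sigma(q)=\lim_n\frac{\secat(q^{\times n})}{n}.
\]
Clearly $\sigma(q^{\times m})=m\sigma(q)$.

The next lemma is the general position argument of the introduction.
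It is an explicit form of the Eilenberg--Zilber approximation of the diagonal.

\begin{lemma}[Staggered walls]\label{lem:stagger}
Let $f=q^{*(c+1)}$. For all $n\geq1$ and $t\geq0$ there is a map over $X^n$
\[
 (f^{\times n})^{*(t+1)}\longrightarrow(q^{\times n})^{*(N+1)},
 \qquad N=cn+(c+1)t .
\]
\end{lemma}
\begin{proof}
Let $B$ be the total space of the source, with barycentric coordinates
$\lambda_0,\dots,\lambda_t$. Let $q_i$ be the pullback of $q$ to $B$ along the
$i$th coordinate of $X^n$. On $\{\lambda_j>0\}$ we have, for each $i$, a
partition of unity $(\mu_{j,i,a})_{0\leq a\leq c}$ and sections of $q_i$ where
its members are positive.

Choose numbers $\delta_{ij}\in\bigl(0,\frac1{2t+2}\bigr)$, for $1\leq i\leq n$
and $0\leq j\leq t$, linearly independent over $\Q$. Choose
$\eps\in\bigl(0,\frac1{2t+2}\bigr)$ so small that every nonempty signed sum of
distinct $\delta_{ij}$ has absolute value greater than $n\eps$. Put
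\[
 \psi_{ij}=\max\bigl\{0,\ \eps+\lambda_j+\delta_{ij}
            -\max_l(\lambda_l+\delta_{il})\bigr\}.
\]
For each $i$ some $\psi_{ij}$ is positive. Since
$\max_l\lambda_l\geq\frac1{t+1}$, positivity of $\psi_{ij}$ implies
positivity of $\lambda_j$.

Fix a point of $B$, and form the bipartite graph with an edge $(i,j)$ whenever
$\psi_{ij}>0$. If $i$ is adjacent to both $j$ and $j'$, then
\[
 |\lambda_j+\delta_{ij}-\lambda_{j'}-\delta_{ij'}|<\eps .
\]
Adding these differences around a cycle would cancel the $\lambda_j$ and
contradict the choice of $\eps$. The graph is therefore a forest on $n+t+1$
vertices, and it has at most $n+t$ edges.

The functions $\psi_{ij}\,\mu_{j,i,a}$ extend continuously by zero. At most
$(c+1)(n+t)=N+n$ of them are positive at any point.
Lemma~\ref{lem:support} applies.
\end{proof}

\subsection{Sections with coefficients}
We use parametrized spectra and stable Euler classes as in \cite{CJ,KW}.
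For a parametrized spectrum $\E$ over $X$, let $\Gamma(X;\E)$ be its spectrum
of sections. Since $X$ is finite, this functor commutes with smash products
by constant spectra, and it takes external smash products to smash products.
If the fibres of $\E$ are connective, then $\pi_i\Gamma(X;\E)=0$ for $i<-d$.

For a fibration $f\colon Y\to X$ there is a fibrewise cofibre sequence
\[
 \Sigma^\infty_X Y_+\longrightarrow\Sph_X\longrightarrow J_f .
\]
The second map is the \emph{Euler class} $e(f)\in\pi_0\Gamma(X;J_f)$.
Let $E$ be a homotopy associative ring spectrum. An \emph{$E$-section} of $f$
is an element of $\pi_0\Gamma(X;E\wedge\Sigma^\infty_XY_+)$ that maps to
$1\in E^0(X)$. One exists if and only if $e(f)$ vanishes in
$E_0\Gamma(X;J_f)$. For a fibrewise join one has
\[
 J_{f*g}\simeq J_f\wedge J_g,\qquad e(f*g)=e(f)\,e(g).
\]

Let $\secat_E q$ be the least $k$ for which $q^{*(k+1)}$ has an $E$-section.
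Thus $\cat_E X=\secat_E p_X$ and $\Qcat X=\secat_{\Sph}p_X$. Maps over the
base carry $E$-sections to $E$-sections, and external products of
$E$-sections are $E$-sections. By \eqref{eq:product-map}, $\secat_E$ is
subadditive.

There is also a map from $(q\times q')^{*(k+k')}$ to the external join of
$q^{*k}$ and $q'^{*k'}$. It projects the first $k$ entries to $q$ and the
remaining entries to $q'$. Consequently, in $E$-homology,
\begin{equation}\label{eq:lower}
 e(q)^k\times e(q')^{k'}\neq0\quad\Longrightarrow\quad
 \secat_E(q\times q')\geq k+k' .
\end{equation}
If $K$ is a Morava $K$-theory, $H\F_p$, or $H\Q$, the Künneth theorem and
\eqref{eq:lower} show that $\secat_K$ is additive. In particular
\begin{equation}\label{eq:Morava}
 \secat_Kq\leq\sigma(q).
\end{equation}

\section{Stable sections and products}\label{sec:stable}
The following proposition is the only place where stable sections are
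converted into genuine ones. Nothing is assumed about the dimension of the
second base.

\begin{proposition}\label{prop:stable}
Let $q\colon Z\to X$ be a fibration and $c=\secat_{\Sph}q$. Let $g$ be a
fibration over any space $B$ with $\secat g\leq t$, where $t\geq d+1$. Then
$\secat(q\times g)\leq c+t$.
\end{proposition}
\begin{proof}
Put $N=c+t$ and $[t]=\{0,\dots,t\}$. For a nonempty subset $S\subset[t]$, let
$\Delta^S$ be the corresponding face of $\Delta^t$. Let $T_S\to X$ be the
$(N+1)$-fold fibrewise join of $Z\times S\to X$. These spaces increase with
$S$. We shall construct a map over $X$
\begin{equation}\label{eq:h}
 h\colon X\times\Delta^t\longrightarrow T_{[t]}
 \qquad\text{with}\qquad h(X\times\Delta^S)\subset T_S\ \text{ for all }S .
\end{equation}

This will prove the proposition. Indeed, a section of $g^{*(t+1)}$ consists of
a map $\lambda\colon B\to\Delta^t$ and sections $s_j$ of $g$ over
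$\{\lambda_j>0\}$. If an entry $(z,j)$ has positive weight in
$h(x,\lambda(y))$, then $\lambda_j(y)>0$ by \eqref{eq:h}. Replacing every such
entry by $(z,s_j(y))$ gives a section of $(q\times g)^{*(N+1)}$ over
$X\times B$.

Let $Y\to X$ be $q^{*(c+1)}$. Apply Lemma~\ref{lem:support} on
$Y\times\Delta^t$ to the barycentric coordinates of the two factors. Use the
pullback of $q$ for the first factor, and the trivial covering with fibre
$[t]$ for the second. We obtain a map over $X$
\[
 \theta\colon Y\times\Delta^t\longrightarrow T_{[t]} .
\]
The label $j$ is used only where the $j$th coordinate of $\Delta^t$ is
positive. Hence $\theta(Y\times\Delta^S)\subset T_S$.

For a space $F$, let $Q'F$ be the homotopy fibre of
$\Omega^\infty\Sigma^\infty F_+\to\Omega^\infty\Sph$ over $1$. There are
natural maps $F\to Q'F$ and $Q'F\times K\to Q'(F\times K)$. Apply $Q'$
fibrewise over $X$. An $\Sph$-section of $Y\to X$ is a section of $Q'Y\to X$.
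Such a section and $\theta$ give maps
\[
 X\times\Delta^S\longrightarrow Q'Y\times\Delta^S\longrightarrow
 Q'(Y\times\Delta^S)\longrightarrow Q'T_S
\]
that are compatible with inclusions of subsets.

The fibres of $T_S$ are joins of $N+1$ nonempty spaces, so they are
$(N-1)$-connected, and $N\geq2$. By the Freudenthal theorem, $T_S\to Q'T_S$ is
$(2N-1)$-connected on fibres. Replace this map by its fibrewise mapping path
fibration, whose total space retracts to $T_S$ naturally in $S$. We lift the
maps above by induction on $|S|$, and for each $S$ by induction on the cells
$e$ of $X$. At each step a lift has to be extended over $e\times\Delta^S$ from
its boundary. The dimension of this cell is at most
\[
 d+t\leq2t-1\leq2N-1,
\]
so there is no obstruction. Composing with the retractions gives
\eqref{eq:h}.
\end{proof}

\begin{corollary}\label{cor:stable}
One has $\secat(q^{\times n})\leq n\secat_{\Sph}q+d+1$ for all $n$.
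In particular $\sigma(q)\leq\secat_{\Sph}q$.
\end{corollary}
\begin{proof}
Use induction on $n$, beginning with $n=0$. Apply the proposition with
$g=q^{\times(n-1)}$ and $t=(n-1)\secat_{\Sph}q+d+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
The two inequalities are the proposition and its corollary for path
fibrations. A product of $s$ spheres has category $s$, which gives the upper
bound in the last assertion.

The lower bound follows from $\Qcat(X\times S^k)\geq\Qcat X+1$, which is due
to Vandembroucq \cite{Vandembroucq}. We recall the reason. The generator of
the reduced stable cohomotopy group of $S^k$ in degree $k$ vanishes on the
path space. It is therefore the image of $e(p_{S^k})$ under a map of
coefficients. External multiplication by this generator is split injective
for all parametrized coefficients over $X$. Now use \eqref{eq:lower}.
\end{proof}

\section{Cobordism sections of powers}\label{sec:MU}
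Let $I_p$ be the fibre of the unit $\Sph_{(p)}\to\BP$. Its homotopy groups
vanish below degree $2p-3$. We use the following form of the nilpotence
theorem of Devinatz, Hopkins, and Smith \cite{DHS,HS}. It says that the
Adams--Novikov spectral sequence of a connective spectrum has a sublinear
vanishing curve that is independent of the spectrum.

\begin{theorem}[Hopkins--Smith]\label{thm:vanishing}
For every prime $p$ and every $\eps>0$ there is an integer $D_0$ with the
following property. If $D\geq D_0$, if $s\geq\eps D$, and if $W$ is a
$p$-local spectrum with $\pi_iW=0$ for $i<-D$, then the map
$\pi_0(I_p^{\wedge s}\wedge W)\to\pi_0W$ is zero.
\end{theorem}

The theorem rests on the genericity of vanishing lines \cite{HPS}. For this
formulation see \cite{Mathew} and \cite[Appendix~B]{BHS}.

\begin{proposition}\label{prop:MU}
If a fibration $f$ over $X$ has an $\MU$-section, then
$\secat_{\Sph}(f^{\times n})=o(n)$.
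\end{proposition}
\begin{proof}
Fix $n$, and write
\[
 J=J_{f^{\times n}},\qquad W_s=\Gamma(X^n;J^{\wedge s}),\qquad
 e=e(f^{\times n})\in\pi_0W_1 .
\]
The homotopy groups of $W_s$ vanish below degree $-dn$.

The fibration $f^{\times n}$ has an $\MU$-section, so $e$ vanishes in
$\MU_0W_1$. It therefore vanishes in $\BP_0W_1$ at each prime $p$, and its
$p$-localization lifts to $I_p\wedge W_1$. The pairing
$W_1^{\wedge s}\to W_s$ then shows that the $p$-localization of $e^s$ lifts to
$I_p^{\wedge s}\wedge W_s$.

Let $\eps>0$ and $s=\lfloor\eps dn\rfloor+1$. If $2p-3\geq1/\eps$, then
$(2p-3)s>dn$, so $\pi_0(I_p^{\wedge s}\wedge W_s)=0$. At each of the finitely
many other primes, Theorem~\ref{thm:vanishing} shows that $e^s$ vanishes once
$n$ is large. Thus, for large $n$, the element $e^s$ vanishes at every prime
and is zero. It is the Euler class of $(f^{\times n})^{*s}$, so
$\secat_{\Sph}(f^{\times n})\leq\eps dn$.
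\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q$ be a fibration over $X$. Put $c=\secat_{\MU}q$ and $f=q^{*(c+1)}$.
By Lemma~\ref{lem:stagger} and Proposition~\ref{prop:MU},
\[
 \secat_{\Sph}(q^{\times n})\leq cn+(c+1)\secat_{\Sph}(f^{\times n})
 =cn+o(n).
\]
Corollary~\ref{cor:stable}, applied to $q^{\times n}$, shows that the left
side is at least $n\sigma(q)$. Hence $\sigma(q)\leq\secat_{\MU}q$.

This inequality holds for every fibration over a finite connected complex.
Applying it to $q^{\times n}$ gives
\begin{equation}\label{eq:sandwich}
 n\sigma(q)\leq\secat_{\MU}(q^{\times n})\leq\secat(q^{\times n})
 =n\sigma(q)+o(n).
\end{equation}
All the assertions follow from \eqref{eq:sandwich}.
\end{proof}

\section{The complex associated with a stable map}\label{sec:family}
Let $A$ be a finite connected pointed complex. Put $W=S^2\vee\Sigma A$ and
$V=\Sigma^2A$. Let $w\colon V\to W$ be the generalized Whitehead product,
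whose mapping cone is $S^2\times\Sigma A$. For a map
$\phi\colon\Sigma B\to V$ that is the suspension of a map of finite connected
complexes, define
\[
 X_\phi=W\cup_{w\circ\phi}C\Sigma B .
\]
This complex is simply connected and has category at most two. Let
$\pi\colon X_\phi\to\Sigma^2B$ collapse $W$. Since $\Sigma w$ is null, $\pi$
has a stable section. The composite
\begin{equation}\label{eq:delta}
 \delta\colon X_\phi\longrightarrow S^2\times\Sigma A\longrightarrow
 S^2\wedge\Sigma A=\Sigma V
\end{equation}
equals $\Sigma\phi\circ\pi$, and it factors through the reduced diagonal of
$X_\phi$.

\subsection{A second cone decomposition}
Let $C_\phi$ be the mapping cone of $\phi$; it is a suspension. The space
$X_\phi$ is the homotopy pushout of $W\leftarrow V\to C_\phi$. Since $V$ is a
suspension, this gives an equivalence
\begin{equation}\label{eq:cone}
 X_\phi\simeq Y\cup CV,\qquad Y=W\vee C_\phi .
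\end{equation}
Here $Y$ is a suspension, and collapsing $Y$ gives the map $\pm\delta$.

\begin{lemma}\label{lem:null}
Let $E$ be $\MU$ or $H\Z$. If $E\wedge\phi$ is null as a map of $E$-modules,
then $\cat_E(X_\phi)\leq1$.
\end{lemma}
\begin{proof}
The Euler class of $G_1(X_\phi)$ vanishes on the suspension $Y$. It suffices
to show that $\pi_0\Gamma(X_\phi;\E)\to\pi_0\Gamma(Y;\E)$ is injective for
every parametrized $E$-module $\E$. The Mayer--Vietoris sequence of the
pushout reduces this to the surjectivity of
\[
 \pi_1\Gamma(C_\phi,*;\E)\longrightarrow\pi_1\Gamma(V,*;\E).
\]

Let $\E_*$ be the fibre at the base point. For a reduced suspension
$\Sigma K$ over $X_\phi$, trivializing $\E$ on the cone $CK$ identifies
$\Gamma(\Sigma K,*;\E)$ with the function spectrum $F(\Sigma K,\E_*)$.
This is natural for suspended maps, and $V\to C_\phi$ is a suspended map.
Finally, $F(C_\phi,\E_*)\to F(V,\E_*)$ is surjective on homotopy groups,
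because $\E_*$ is an $E$-module and $E\wedge\phi$ is null.
\end{proof}

\subsection{A lower bound for the category of powers}
The next lemma is a version of Iwase's product filtration \cite{Iwase}.
Choose CW complexes $*=F_0\subset F_1\subset F_2$ such that
$F_1\to F_2$ is equivalent to the evaluation $\Sigma\Omega X\to X$. Put
\[
 P_N=\bigcup_{k_1+\dots+k_n\leq N}F_{k_1}\times\dots\times F_{k_n}
 \subset F_2^n .
\]

\begin{lemma}\label{lem:compress}
If $\cat(X^n)\leq N$, then $P_N\to F_2^n$ has a homotopy section.
\end{lemma}
\begin{proof}
Let $\Phi_k$ be the space of paths in $F_2$ from the base point to $F_k$, and
put $\Phi_3=\Phi_2$. The inclusion $\Phi_0\to\Phi_1$ is null, because
$\Omega F_1\to\Omega F_2$ has a homotopy section. The space $\Phi_2$ is
contractible. By homotopy extension there is a contraction $H$ of $\Phi_2$ to
the constant path with $H(\Phi_k\times[0,1])\subset\Phi_{k+1}$.

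The homotopy fibre of $P_j\to F_2^n$ is
$\Psi_j=\bigcup_{k_1+\dots+k_n\leq j}\prod_i\Phi_{k_i}$. Applying $H$ to one
coordinate at a time contracts $\Psi_{j-1}$ inside $\Psi_j$. The Ganea space
$G_j(X^n)$ is obtained from $G_{j-1}(X^n)$ by attaching a cone on the fibre
of the Ganea fibration. By induction on $j$, therefore, $G_j(X^n)\to X^n$
lifts up to homotopy to $P_j$. Compose with a section of $G_N(X^n)\to X^n$.
\end{proof}

Suppose now that $\Sigma^2B=S^M$ is a sphere. Regard $\Sigma\phi$ as a stable
map $\Sph\to\Sigma^{-M}\Sigma^\infty\Sigma V$. Represent the map from its
fibre to $\Sph$ by an inclusion of CW spectra $C\subset S'$, with
$S'\simeq\Sph$. Let $\Fil_t^n\subset S'^{\wedge n}$ be the union of the smash
products in which at most $t$ factors are $S'$ and the others are $C$.

\begin{proposition}\label{prop:lower}
If $\cat(X_\phi^n)\leq n+t$, with $t\geq0$, then
$\Fil_t^n\to S'^{\wedge n}\simeq\Sph$ has a section.
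\end{proposition}
\begin{proof}
The map $\delta$ of \eqref{eq:delta} factors through the reduced diagonal, so
it is null on the suspension $F_1$. The restriction of $\pi$ to $F_1$
therefore lifts stably to $\Sigma^MC$. We may represent $\pi$ by a map of pairs
\[
 (\Sigma^\infty F_2,\Sigma^\infty F_1)\longrightarrow(\Sigma^MS',\Sigma^MC).
\]

The image of $P_{n+t}$ in $F_2^{\wedge n}$ is the union of the smash products
with at most $t$ factors $F_2$ and all other factors $F_1$. By
Lemma~\ref{lem:compress}, the map
\[
 \Sigma^\infty X_\phi^n\longrightarrow\Sigma^\infty X_\phi^{\wedge n}
 \xrightarrow{\ \pi^{\wedge n}\ }S^{Mn}
\]
factors through $\Sigma^{Mn}\Fil_t^n$. This map has a section, since $\pi$ has
a stable section.
\end{proof}

\section{Fractional growth rates and the choice of coefficients}
\label{sec:fraction}
The complex $X_b$ is $X_\phi$ for $A=S^1\cup_{p^b}e^2$. Here
$V=S^3\cup_{p^b}e^4$, and $\phi\colon S^3\to V$ is $p$ times the inclusion of
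the bottom cell.

\subsection{The upper bound}
\begin{lemma}\label{lem:upper}
One has $\cat(X_b^b)\leq2b-1$.
\end{lemma}
\begin{proof}
Let $\widehat X=Y\cup CV$ be the model \eqref{eq:cone} of $X_b$. Let
$U\subset\widehat X^b$ consist of the points with some coordinate in $Y$.
This is stage $2b-1$ of the product of the cone decompositions
$*\subset Y\subset\widehat X$, so $\cat U\leq2b-1$.

The space $U$ is simply connected and $\widehat X^b/U=(\Sigma V)^{\wedge b}$.
Hence the pair $(\widehat X^b,U)$ is $(4b-1)$-connected, and its homotopy
group in degree $4b$ is $\Z/p^b$. Since $\dim X_b^b=4b$, there is a single
obstruction to compressing the equivalence $X_b^b\to\widehat X^b$ into $U$.
It is the pullback of the fundamental class of $(\Sigma V)^{\wedge b}$ in
$H^{4b}(-;\Z/p^b)$.

The map $X_b^b\to(\Sigma V)^{\wedge b}$ factors, up to sign, through
$(\Sigma\phi)^{\wedge b}\colon S^{4b}\to(\Sigma V)^{\wedge b}$. This last map
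is $p^b$ times the inclusion of the bottom cell. The obstruction is therefore
zero, and $X_b^b$ is dominated by $U$.
\end{proof}

\subsection{The lower bound}
The lower bound measures the $p$-divisibility of a rational cocycle on the
stages of the filtration.

\begin{proof}[Proof of Theorem~\ref{thm:examples}\textup{(a)}]
Split the $n$ factors into $\lfloor n/b\rfloor$ blocks of size $b$ and a
remainder. Lemma~\ref{lem:upper} and the product inequality give
$\cat(X_b^n)\leq2n-\lfloor n/b\rfloor$.

For the converse, the spectrum $C$ has a cell $f$ of dimension $-1$ and cells
$e,f'$ of dimension $0$. We obtain $S'$ by attaching a cone on the Moore
spectrum formed by $f$ and $f'$. This adds cells $g$ and $g'$ of dimensions
$0$ and $1$. The cellular differential is
\[
 \partial e=pf,\qquad\partial f'=p^bf,\qquad\partial g=f,\qquad
 \partial g'=f'-p^bg .
\]
The homology of $S'$ is generated by $e-pg$. Define a rational cochain $\chi$
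of degree zero by
\[
 \chi(e)=0,\qquad\chi(f')=-p^{b-1},\qquad\chi(g)=-p^{-1}.
\]
It vanishes on $\partial g'$ and takes the value one on $e-pg$.

Suppose $\cat(X_b^n)\leq n+t$ with $t\geq0$. By
Proposition~\ref{prop:lower}, there is an integral cycle $\zeta$ in
$\Fil_t^n$ with $\chi^{\otimes n}(\zeta)=1$. A cell of $\Fil_t^n$ on which
$\chi^{\otimes n}$ is nonzero has $j\leq t$ factors $g$ and $n-j$ factors
$f'$. The value of $\chi^{\otimes n}$ on it is $\pm p^{(b-1)n-bj}$.
These values cannot all be divisible by $p$. Therefore $bt\geq(b-1)n$, that
is, $t\geq n-\lfloor n/b\rfloor$.
\end{proof}

Since $2-1/b$ is not an integer, $\sigma(X_b)$ exceeds every lower bound
\eqref{eq:Morava}. It is also smaller than $\cat_{\MU}(X_b)=2$. Thus the
infimum in Theorem~\ref{thm:main} need not be attained at $n=1$.

\subsection{Ordinary homology does not suffice}
\begin{proof}[Proof of Theorem~\ref{thm:examples}\textup{(c)}]
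Let $p$ be odd and let $V$ be a mod $p$ Moore space of large dimension. Take
for $\phi\colon\Sigma^{2p-2}V\to V$ the Adams map \cite{Adams}, chosen to be a
suspension. For degree reasons $H\Z\wedge\phi$ is null as a map of
$H\Z$-modules. Lemma~\ref{lem:null} and subadditivity give
$\cat_{H\Z}(X_\phi^n)\leq n$.

The map $\phi$ is an isomorphism on the nonzero groups $K(1)_*$, and $\pi$ has
a stable section. Hence the map $X_\phi^n\to(\Sigma V)^{\wedge n}$ induced by
$\delta$ is nonzero in $K(1)$-homology. It factors through the $2n$-fold
reduced diagonal of $X_\phi^n$, so $\cat(X_\phi^n)\geq2n$. The reverse
inequality holds because $\cat X_\phi\leq2$.
\end{proof}

\section{An unbounded error term}\label{sec:error}
The complex $X_\eta$ is $X_\phi$ for $A=S^1$ and $\phi=\eta$. Since $\eta$
vanishes in $\MU$, Lemma~\ref{lem:null} gives $\cat_{\MU}(X_\eta)\leq1$.
The cup length of $X_\eta^n$ is at least $n$. By Theorem~\ref{thm:main},
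\begin{equation}\label{eq:eta-upper}
 0\leq\cat(X_\eta^n)-n=o(n).
\end{equation}
We show that this difference tends to infinity. For $\phi=\eta$, the map
$C\to\Sph$ is Spanier--Whitehead dual to the inclusion $\Sph\to C\eta$ of the
bottom cell of $C\eta=S^0\cup_\eta e^2$.

\subsection{A vanishing result over the Steenrod algebra}
Let $\A$ be the mod $2$ Steenrod algebra. Let $\Lambda=\A/\!/\B$ be the
quotient Hopf algebra dual to $\F_2[\xi_1^2]\subset\A_*$. It is exterior on
generators of degrees $2,4,8,\dots$, and it has dimension one in each
nonnegative even degree. The following lemma is in the spirit of Ravenel's
theorem that there are no essential maps from $X(n)$ to a finite spectrum for
$n\geq2$ \cite{Ravenel}.

\begin{lemma}\label{lem:Ext}
For finite $\A$-modules $L$ and $N$, one has
$\Ext_{\A}^{*,*}(L,N\otimes\Lambda)=0$.
\end{lemma}
\begin{proof}
Filtering $L$ and $N$ reduces the claim to $L=N=\F_2$. There is a change of
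rings spectral sequence
\[
 \Ext_\Lambda^i(T_j,\Lambda)\Longrightarrow\Ext_{\A}^{i+j}(\F_2,\Lambda),
 \qquad T_j=\Tor_j^{\B}(\F_2,\F_2).
\]
The group on the left is dual to $\Tor_i^\Lambda(\Lambda^\vee,T_j)$.
The algebra $\Lambda$ is a union of finite exterior subalgebras, and
$\Lambda^\vee$ is free over each of them. Hence this group vanishes for $i>0$.

For $i=0$ we compare rates of growth. The May spectral sequence bounds
$\Ext_{\B}(\F_2,\F_2)$ by a polynomial algebra on generators of homological
degree one, with $O(\log^2r)$ generators of internal degree at most $r$.
So the part of $T_j$ of degree at most $r$ has dimension $O(\log^{2j}r)$.
A nonzero homogeneous element of $\Lambda$ is a monomial. Its products with
monomials in the remaining generators are independent, so it generates a
submodule of linear growth. Therefore $\Hom_\Lambda(T_j,\Lambda)=0$.
\end{proof}

\begin{lemma}\label{lem:extend}
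Let $Z$ be a finite spectrum whose homotopy groups are finite $2$-groups, and
let $\alpha\in\pi_0Z$ be nonzero. For some $m$, the class $\alpha$ does not
extend over $\Sph\to C\eta^{\wedge m}$.
\end{lemma}
\begin{proof}
Write $N_m=H^*(C\eta^{\wedge m};\F_2)$. The dual comodule has a basis of
squarefree monomials in classes $b_1,\dots,b_m$, with coaction
$b_i\mapsto\xi_1^2\otimes1+1\otimes b_i$. The elementary symmetric
polynomials $e_k$ in these classes have coaction
\[
 e_k\longmapsto\sum_{i\leq k}\binom{m-i}{k-i}\xi_1^{2(k-i)}\otimes e_i .
\]
If $m+1$ is a power of $2$, then $\binom{m-i}{k-i}\equiv\binom ki\pmod2$ for
$i\leq k\leq m$. In that case $\xi_1^{2k}\mapsto e_k$, for $k\leq m$, is a map
of comodules. Dually, the restriction $N_m\to\F_2$ factors through
$\Lambda/\Lambda^{>2m}$. For every $l$, the restriction $N_{l+m}\to N_l$
therefore factors through $N_l\otimes\Lambda/\Lambda^{>2m}$.

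For fixed $i$ and $l$, the groups
$\Ext_{\A}^{i,i}(H^*Z,N_l\otimes\Lambda/\Lambda^{>2m})$ are finite. Their
inverse limit over $m$ is $\Ext_{\A}^{i,i}(H^*Z,N_l\otimes\Lambda)$, which is
zero by Lemma~\ref{lem:Ext}. A tower of finite groups with zero limit is
pro-zero. Hence
\begin{equation}\label{eq:prozero}
 \Ext_{\A}^{i,i}(H^*Z,N_{l+m})\longrightarrow\Ext_{\A}^{i,i}(H^*Z,N_l)
 \quad\text{is zero for large }m .
\end{equation}

The class $\alpha$ has some finite Adams filtration $s$. Choose
$0=m_0<m_1<\dots<m_{s+1}$ so that restriction from $N_{m_{j+1}}$ to $N_{m_j}$
induces zero on the groups in \eqref{eq:prozero} for all $i\leq s$.
Restriction from $C\eta^{\wedge m_{j+1}}$ to $C\eta^{\wedge m_j}$ then raises
the Adams filtration of any map to $Z$ whose filtration is at most $s$.
If $\alpha$ extended over $C\eta^{\wedge m_{s+1}}$, its filtration would be at
least $s+1$, a contradiction.
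\end{proof}

\subsection{The error tends to infinity}
\begin{proof}[Proof of Theorem~\ref{thm:examples}\textup{(b)}]
Let $u_m\colon\Sph\to W_m$ be the cofibre of $C^{\wedge m}\to\Sph$. By duality,
a class $\alpha\in\pi_0Z$ has zero image in $\pi_0(W_m\wedge Z)$ exactly when
it extends over $C\eta^{\wedge m}$.

Fix $t\geq0$. Start with the bottom cell of the mod $2$ Moore spectrum and
apply Lemma~\ref{lem:extend} $t+1$ times. At each step $Z$ is replaced by
$W_m\wedge Z$, which again satisfies the hypotheses of the lemma. We obtain
$m_0,\dots,m_t$ with $u_{m_0}\wedge\dots\wedge u_{m_t}\neq0$. For
$m=\max_jm_j$, each $u_{m_j}$ factors through $u_m$. Thus
\begin{equation}\label{eq:nonzero}
 u_m^{\wedge(t+1)}\neq0 .
\end{equation}

Let $n\geq(t+1)m$, and choose $t+1$ disjoint blocks of $m$ coordinates.
A set of at most $t$ coordinates misses one of the blocks. The subspectrum
$\Fil_t^n$ is therefore collapsed by the quotient map
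\[
 S'^{\wedge n}\longrightarrow
 \bigl(S'^{\wedge m}/C^{\wedge m}\bigr)^{\wedge(t+1)}
 \wedge S'^{\wedge(n-(t+1)m)} .
\]
This map is $u_m^{\wedge(t+1)}$. By \eqref{eq:nonzero}, the map
$\Fil_t^n\to\Sph$ has no section. Proposition~\ref{prop:lower} gives
$\cat(X_\eta^n)>n+t$ for all $n\geq(t+1)m$. Together with
\eqref{eq:eta-upper}, this proves the assertion.
\end{proof}

\section{Applications and further questions}\label{sec:consequences}
\subsection{The rationality conjecture}
\begin{proof}[Proof of Corollary~\ref{cor:FO}]
We use the inequalities $\cat(X^{r-1})\leq\TC_r(X)\leq\cat(X^r)$ of
\cite{BGRT}. They show that $\TC_r(X)/r$ tends to $\sigma(X)$. If
\eqref{eq:FO} holds, then $\TC_{r+1}(X)-\TC_r(X)$ is eventually a constant
integer, so $\sigma(X)$ is an integer. This fails for $X_b$.

For $X_\eta$, the same inequalities show that the differences
$\TC_{r+1}-\TC_r$ are integers between $0$ and $4$. By
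Theorem~\ref{thm:examples}(b), $\TC_r-r$ is $o(r)$ and unbounded. The
differences are therefore not eventually periodic. Szeg\H{o}'s theorem states
that a power series with finitely many distinct coefficients either has
eventually periodic coefficients or has the unit circle as a natural
boundary. Apply it to $(1-x)\mathcal F_{X_\eta}(x)$.
\end{proof}

\subsection{Symplectic groups and degree one maps}
Theorem~\ref{thm:main} allows growth rates to be computed when the category
itself is out of reach. Schweitzer proved $\cat\mathrm{Sp}(2)=3$
\cite{Schweitzer}, and Iwase and Mimura proved $\cat\mathrm{Sp}(k)\geq k+2$
for $k\geq3$ \cite{IM}.

\begin{corollary}\label{cor:Sp}
If $\MU_*$ has projective dimension at most $c$ over $\MU_*(\Omega X)$, then
$\sigma(X)\leq c$. In particular $\cat(\mathrm{Sp}(k)^n)=kn+o(n)$.
\end{corollary}
\begin{proof}
Parametrized $\MU$-modules over $X$ are modules over $\MU\wedge\Omega X_+$.
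With $J=J_{p_X}$, the class $e(p_X)^{c+1}$ is the composite
\[
 \Sph_X\longrightarrow J\longrightarrow J^{\wedge2}\longrightarrow\cdots
 \longrightarrow J^{\wedge(c+1)} .
\]
Each map is null on fibres, so it induces zero on homotopy groups after
smashing with $\MU$. A composite of $c+1$ such module maps is null when the
homotopy of its source has projective dimension at most $c$
\cite{Christensen}. Thus $\cat_{\MU}(X)\leq c$.

The fibrations $\Omega\mathrm{Sp}(j-1)\to\Omega\mathrm{Sp}(j)\to\Omega S^{4j-1}$
show that the commutative ring $H_*(\Omega\mathrm{Sp}(k);\Z)$ is polynomial on
$k$ even generators. Hence $\MU_*(\Omega\mathrm{Sp}(k))$ is polynomial on $k$
generators over $\MU_*$, and the Koszul resolution gives
$\sigma(\mathrm{Sp}(k))\leq k$. Cup length gives the reverse inequality.
\end{proof}

Rudyak asked whether a degree one map $N\to M$ forces $\cat N\geq\cat M$
\cite{Rudyak}. For stably almost complex manifolds this holds asymptotically.

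\begin{corollary}\label{cor:Rudyak}
Let $f\colon N\to M$ be a map of degree $\pm1$ between closed connected stably
almost complex manifolds. Then $\sigma(M)\leq\sigma(N)$; equivalently,
$\cat(M^n)\leq\cat(N^n)+o(n)$.
\end{corollary}
\begin{proof}
Embed $N$ in $M\times\mathbb R^k$ over $f$, and replace $f$ by a fibration
$\widetilde N\to M$. The normal bundle is stably complex. The fibrewise
Pontryagin--Thom collapse and the Thom isomorphism give an element of
$\pi_0\Gamma(M;\MU\wedge\Sigma^\infty_M\widetilde N_+)$. Its augmentation
$f_!(1)\in\MU^0(M)$ restricts to $\pm1$ at a point. The kernel of this
restriction is nilpotent, so $f_!(1)$ is a unit and $f$ has an $\MU$-section.

If $c=\cat N$, then $f$ lifts to $G_c(M)$, and therefore
$\cat_{\MU}(M)\leq c$. Apply this to $f^{\times n}$ and use
Theorem~\ref{thm:main}.
\end{proof}

There is a similar consequence for Lagrangian intersections. Let $M$ be a
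closed connected manifold. Moyaux and Vandembroucq proved that the zero
section of $T^*M$ meets its image under a compactly supported Hamiltonian
isotopy in at least $\Qcat M+1$ points \cite{MV}. By
Corollary~\ref{cor:stable}, $\Qcat(M^n)\geq n\sigma(M)$. In $T^*(M^n)$ the
number of intersection points is therefore at least $\cat(M^n)-o(n)$, which is
the bound of Lusternik--Schnirelmann theory up to a sublinear error.

\subsection{Further questions}
Theorem~\ref{thm:main} and \eqref{eq:Morava} place $\sigma(X)$ between two
linear invariants:
\[
 \max_K\cat_K(X)\leq\sigma(X)\leq\cat_{\MU}(X).
\]
The complexes $X_b$ show that both inequalities can be strict. We do not know
whether $\sigma(X)$ is always rational. The lower bound for $X_b$ weighs one
step of the Ganea filtration against $b$ powers of $p$. Is $\sigma(X)$ always
the maximum of additive invariants obtained in this way, from valuations on
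$\MU_*$ together with a weight for the filtration?

The sequence $\cat(X_\eta^n)-n$ is bounded above by a constant multiple of the
vanishing curve only after the block argument of Section~\ref{sec:MU}, and our
lower bound for it is not effective. What is its true order of growth, and how
closely does it follow the Adams--Novikov vanishing curve?

Finally, Corollary~\ref{cor:Rudyak} uses the complex orientation of the
manifolds. Does $\sigma(M)\leq\sigma(N)$ hold for every degree one map of
closed oriented manifolds?

\end{document}
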